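\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\cT}{\mathcal T}
\newcommand{\cML}{\mathcal{ML}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\widehat{\mathbb H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Lipschitz maps from products of hyperbolic surfaces and convexity on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proved that an inequality between the simple length spectra of two hyperbolic surfaces always comes from a Lipschitz map. We extend this to any number of surfaces. If $\ell_h\le\sum a_i\ell_{h_i}$ on simple closed curves and $\sum a_i\ge1$, there is an equivariant map from the product of the universal covers of the $h_i$ to that of $h$ which is $a_i$-Lipschitz in the $i$-th variable. The condition on $\sum a_i$ is sharp. Hence the convexity of lengths along earthquakes, shear segments and Weil-Petersson geodesics is induced by maps, and passes to all energy functions. Each energy, the Hamiltonian of the landslide flow in particular, is an upper envelope of length functions plus constants. The main tool is a Kirszbraun-type theorem for anti-de Sitter manifolds and maximal representations.
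\end{abstract}

\maketitle

\section{Introduction and results}

Let $S$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$, Teichm\"uller space $\cT$ and space of measured laminations $\cML$. For a negatively curved metric $h$ on $S$, we write $(H_h,d_h)$ for the universal cover and $\ell_h$ for the length function.

\subsection{Lengths and energies}

Much of the geometry of $\cT$ rests on the following facts.
\begin{enumerate}
\item Lengths are convex along earthquake paths \cite{Ker1}, along Weil-Petersson geodesics \cite{Wol}, and in shear coordinates \cite{BBFS,The,MV1}.
\item If $\ell_h\le a\,\ell_{h_1}$ on simple closed curves, there is an equivariant $a$-Lipschitz map $H_{h_1}\to H_h$ \cite{Thu}.
\item The energy of harmonic maps is Weil-Petersson convex in the target metric \cite{Tro,Yam}. So is the function $F$ which Bonsante, Mondello and Schlenker \cite{BMS2} identified as the Hamiltonian of the landslide flow.
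\end{enumerate}
In \cite{BMS2}, $F$ is treated as an analog of a length function, and its convexity is obtained from a second variation formula. We ask whether there is a general reason for energies to behave like lengths. An energy is an infimum over maps. To compare its values at three points of $\cT$, one has to merge maps into two surfaces into one map to the third, which (2) does not allow. We show that this is always possible when lengths permit it.

\subsection{Thurston's theorem for several surfaces}

\begin{defi}
Let $h,h_1,\dots,h_k\in\cT$ and $a_1,\dots,a_k\ge0$. A \emph{map of weights $(a_i)$} from $(h_1,\dots,h_k)$ to $h$ is a map $m:H_{h_1}\times\dots\times H_{h_k}\to H_h$, equivariant for the diagonal action of $\Gamma$, such that for all $x,y$
$$ d_h(m(x),m(y))\le\sum_i a_i\,d_{h_i}(x_i,y_i)~. $$
\end{defi}

\begin{theorem}\label{tm:main}
Assume that $\sum a_i\ge1$. The following are equivalent.
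\begin{enumerate}
\item $\ell_h(\gamma)\le\sum a_i\ell_{h_i}(\gamma)$ for every simple closed curve $\gamma$.
\item There is a map of weights $(a_i)$ from $(h_1,\dots,h_k)$ to $h$.
\end{enumerate}
\end{theorem}

The case $k=1$ is Thurston's theorem, which is used in the proof. For $k=2$ the statement fails for every value of $a_1+a_2$ in $(0,1)$, see Proposition \ref{pr:sharp}. Combining Theorem \ref{tm:main} with fact (1) above gives the following.

\begin{cor}\label{cr:path}
Let $(h_t)_{t\in[0,1]}$ be an earthquake path, a Weil-Petersson geodesic, or a segment in the shear coordinates of a maximal lamination. For each $t$ there is a map of weights $(1-t,t)$ from $(h_0,h_1)$ to $h_t$.
\end{cor}

\subsection{Energies are envelopes of lengths}

Fix a compact connected Riemannian $n$-manifold $N$, a homotopy class of maps $N\to S$, an exponent $p\in[1,\infty]$, and a norm $\|\cdot\|$ on $\mathrm{Hom}(\R^n,\R^2)$ invariant under $O(n)\times O(2)$. We call \emph{energy} any function on $\cT$ of the form
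$$ \cE(h)=\inf_u\big\|\,\|du\|\,\big\|_{L^p(N)}~, $$
where $u:N\to(S,h)$ ranges over the Lipschitz maps in the given class. Examples are the length of a closed curve and the square root of the energy of a harmonic map.

\begin{theorem}\label{tm:energy}
Let $\cE$ be an energy.
\begin{enumerate}
\item If $\sum a_i\ge1$ and $\ell_h\le\sum a_i\ell_{h_i}$ on simple closed curves, then $\cE(h)\le\sum a_i\cE(h_i)$.
\item For every $h\in\cT$ there are a constant $c\ge0$ and a finite positive measure $\nu$ on a compact subset of $\cML$ such that
$$ \cE(g)\ge c+\int\ell_g(\mu)\,d\nu(\mu)\qquad\text{for all } g\in\cT~, $$
with equality at $g=h$.
\end{enumerate}
\end{theorem}

So every energy is convex along every path on which the lengths of simple closed curves are convex. No regularity or uniqueness of minimizers is involved.

\subsection{The landslide Hamiltonian}

Given $h^\star,h\in\cT$, write the pull-back of $h$ by the minimal Lagrangian map $(S,h^\star)\to(S,h)$ isotopic to the identity as $h^\star(b\,\cdot,b\,\cdot)$, with $b$ positive and self-adjoint. Then $F(h^\star,h)=\int_S\tr(b)\,da_{h^\star}$.

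\begin{cor}\label{cr:F}
The function $F(h^\star,\cdot)$ is an energy, so Theorem \ref{tm:energy} applies to it. It is convex in all shear coordinates, and strictly convex along every non-constant earthquake path.
\end{cor}

Landslides themselves satisfy a trigonometric version of Corollary \ref{cr:path}, see Proposition \ref{pr:landslide}.

\subsection{Anti-de Sitter manifolds and maximal representations}

Let $V=\R^{2,q+1}$ with $q\ge1$, and let $\HH=\{X\in V:\la X,X\ra=-1\}$. The symmetric space $\cZ$ of $O(V)$ is the set of negative definite subspaces $\zeta$ of dimension $q+1$. Each of them gives a \emph{timelike sphere} $\mathbb S_\zeta=\zeta\cap\HH$. We endow $\cZ$ with the distance $\delta$ defined by the operator norm (Section \ref{ssc:pseudo}). For a representation $\rho:\Gamma\to O(V)$, let $L(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$.

\begin{theorem}\label{tm:ads}
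Let $\rho:\Gamma\to SO_0(2,q+1)$ be maximal, with signs normalized as in Section \ref{ssc:max}. Let $g$ be a Riemannian metric on $S$ of curvature at most $-1$. The following are equivalent.
\begin{enumerate}
\item $\ell_g(\gamma)\le L(\gamma)$ for all $\gamma\in\Gamma$.
\item There are an invariant set $\Sigma\subset\HH$, meeting each timelike sphere exactly once, and an equivariant map $f:\Sigma\to H_g$, such that $\cosh d_g(f(X),f(Y))\le-\la X,Y\ra$ for all $X,Y\in\Sigma$.
\item There is an equivariant $1$-Lipschitz map $(\cZ,\delta)\to H_g$.
\end{enumerate}
\end{theorem}

For $q=1$, $\rho$ is the holonomy of a globally hyperbolic anti-de Sitter manifold, $\Sigma$ is an achronal surface, and (3) is a map of weights $(\frac12,\frac12)$ from the left and right metrics to $g$.

\subsection{Related work and limits of the results}

Gu\'eritaud and Kassel \cite{GK} reproved and extended Thurston's theorem using the Kirszbraun--Valentine theorem \cite{Val}. That extension theorem fails for products with the sum of the distances. Our proof of Theorem \ref{tm:ads} keeps its Gram matrix computation, and adds as an unknown a point on each timelike sphere.

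Mazzoli and Viaggi \cite{MV1,MV2} showed that midpoints in shear coordinates are the intrinsic metrics of pleated surfaces in anti-de Sitter space. They obtained statement (2) of Theorem \ref{tm:ads} for pleated surfaces, and studied the set of hyperbolic metrics satisfying (1). The existence of a hyperbolic metric satisfying (1) is due to Collier, Tholozan and Toulisse \cite{CTT}. Weil-Petersson convexity of energies with more general domains is proved in \cite{KWZ,KT}.

The conjecture of \cite{BMS2} on anti-de Sitter manifolds with smooth convex boundary was recently proved by Prosanov, Schlenker and Smith \cite{PSS}. The present paper does not settle a previously stated conjecture. Along Weil-Petersson geodesics it explains the convexity of $F$, but gives no explicit lower bound on the Hessian.

\subsection{Content of the paper}

Section 2 recalls the results that we use. Theorem \ref{tm:ads} is proved in Section 3, and Theorem \ref{tm:main} in Section 4. Section 5 deals with energies and landslides.

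\section{Notations and background material}

\subsection{Lengths and Lipschitz maps}

Length extends continuously to $\cT\times\cML$, and weighted simple closed curves are dense in $\cML$. A closed subset of $\cT$ on which the length of each curve is bounded is compact. For $g,h\in\cT$ put
$$ R(g,h)=\max_{\mu\in\cML\setminus0}\ell_h(\mu)/\ell_g(\mu)~. $$
This function is continuous.

\begin{theorem}[\cite{Thu}, see also \cite{GK}]\label{tm:thurston}
There is an equivariant $R(g,h)$-Lipschitz map $H_g\to H_h$. If $R(g,h)>1$, one geodesic lamination contains the supports of all the $\mu$ realizing the maximum.
\end{theorem}

We also use the following remark. If the generators of $\Gamma$ move a point of $H_g$ by a bounded amount, this point stays in a compact set. Otherwise $\Gamma$ would fix a point at infinity.

\subsection{Shear coordinates}

\begin{theorem}\label{tm:shear}
Let $\lambda$ be a maximal geodesic lamination on $S$.
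\begin{enumerate}
\item The shear coordinates $\sigma_\lambda$ are a homeomorphism from $\cT$ onto an open convex cone in a finite-dimensional vector space \cite{Thu,Bon}.
\item If $\mu\in\cML$ is supported in $\lambda$, then $\ell_h(\mu)$ is linear in $\sigma_\lambda(h)$ \cite{Bon}.
\item The length of every closed curve, and of every measured lamination, is convex in $\sigma_\lambda(h)$ \cite{The,MV1}.
\end{enumerate}
\end{theorem}

In (3), non-simple curves reduce to simple ones: they have simple lifts to finite covers \cite{Sco}, and shear coordinates pull back linearly.

\subsection{Timelike spheres}\label{ssc:pseudo}

Changing the sign of the form on $\zeta\in\cZ$ gives a Euclidean norm on $V$. Let $\|\cdot\|_\zeta$ be the associated operator norm, and set $\delta(\zeta,A\zeta)=\log\|A\|_\zeta$ for $A\in O(V)$. By the Cartan decomposition, any $\zeta'$ is the image of $\zeta$ by two commuting boosts of parameters $r_1\ge r_2\ge0$, in orthogonal planes each spanned by a vector of $\zeta$ and a vector of $\zeta^\perp$. Then $\delta(\zeta,\zeta')=r_1$. In suitable orthonormal bases the pairing $-\la\cdot,\cdot\ra$ between $\zeta$ and $\zeta'$ is diagonal, with entries $\cosh r_1,\cosh r_2,1,\dots,1$. Hence
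\begin{equation}\label{eq:bound}
-\la X,Y\ra\le\cosh\delta(\zeta,\zeta')\qquad\text{for } X\in\mathbb S_\zeta,\ Y\in\mathbb S_{\zeta'}~.
\end{equation}

\subsection{Maximal representations}\label{ssc:max}

A maximal representation $\rho$ is Anosov with respect to the stabilizer of an isotropic line, and its limit curve is negative \cite{BILW,CTT,DGK}. We multiply $\rho$ by a suitable character $\Gamma\to\{\pm1\}$, which changes neither $L$ nor the action on $\cZ$. The limit curve then lifts to a continuous equivariant family of open null half-lines $\xi(a)$, $a\in\partial\Gamma$, with the following properties (see \cite{GGKW} for the second).
\begin{itemize}
\item[(M1)] If $a\ne b$, $\alpha\in\xi(a)$ and $\beta\in\xi(b)$, then $\la\alpha,\beta\ra<0$.
\item[(M2)] If $\gamma_n\to a$ and $\gamma_n^{-1}\to b$ in $\Gamma\cup\partial\Gamma$, a subsequence of $\rho(\gamma_n)/\|\rho(\gamma_n)\|$ converges to $Y\mapsto-\la Y,\beta\ra\alpha$, for some $\alpha\in\xi(a)$ and $\beta\in\xi(b)$.
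\end{itemize}
In particular $\|\rho(\gamma)\|\to\infty$ as $\gamma\to\infty$, so $\Gamma$ acts freely on $\cZ$. We write $\gamma X$ for $\rho(\gamma)X$, and set
$$ \Lambda=\bigcup_a\xi(a)~,\qquad \Omega=\{X\in\HH:\la X,\alpha\ra<0\ \text{for all }\alpha\in\Lambda\}~. $$
The set $\Omega$ is open and invariant.

\subsection{The anti-de Sitter case}\label{ssc:ads}

For $q=1$, take $V=M_2(\R)$ with the quadratic form $-\det$. Given $h_1,h_2\in\cT$, lift their holonomies to $\rho_1,\rho_2:\Gamma\to SL(2,\R)$ and put $\rho(\gamma)X=\rho_1(\gamma)X\rho_2(\gamma)^{-1}$. This representation is maximal. It is the holonomy of the anti-de Sitter manifold with left and right metrics $h_1,h_2$ \cite{Mes}.

The plane spanned by $SO(2)$ has stabilizer $SO(2)\times SO(2)$, so $\cZ=H_{h_1}\times H_{h_2}$ equivariantly. The operator norm of $X\mapsto AXB^{-1}$ is $\|A\|\,\|B^{-1}\|$. Therefore
\begin{equation}\label{eq:ads}
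\delta=\tfrac12(d_{h_1}+d_{h_2})~,\qquad L=\tfrac12(\ell_{h_1}+\ell_{h_2})~.
\end{equation}

\section{A Lorentzian extension theorem}

This section proves Theorem \ref{tm:ads}. If (2) holds, send $\zeta$ to the image by $f$ of the point $\Sigma\cap\mathbb S_\zeta$; by (\ref{eq:bound}) this gives (3). If (3) holds, apply the Lipschitz inequality to $\zeta$ and $\gamma^n\zeta$, divide by $n$ and let $n\to\infty$; this gives (1).

From now on we assume (1), and write $d=d_g$. For $K>1$ put
$$ \kappa(x,y)=\cosh(d(x,y)/K)~. $$
This function is smooth on $H_g\times H_g$, being a smooth function of $d^2$.

\subsection{Behavior at infinity}

\begin{lemma}\label{lm:graph}
\begin{enumerate}
\item Every timelike sphere contains a sum of two non-proportional vectors of $\Lambda$.
\item If $Z\ne0$ is null and $\la Z,\alpha\ra\le0$ for all $\alpha\in\Lambda$, then $Z\in\Lambda$.
\end{enumerate}
\end{lemma}

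\begin{proof}
Write $V=\zeta^\perp\oplus\zeta$, so that the form is $z\cdot z'-w\cdot w'$. Each $\xi(a)$ contains one vector $(z,w)$ with $|z|=|w|=1$. Two such vectors with the same $z$ have non-negative product. So by (M1) the map $a\mapsto z$ is injective, hence a homeomorphism onto the unit circle. Write these vectors as $(z,w(z))$.

The sum of $(z,w(z))$ and $(-z,w(-z))$ lies in $\zeta$, and has negative square by (M1). Rescaling it gives (1). For (2), scale $Z=(z,w)$ so that $|z|=|w|=1$. Pairing with $(z,w(z))$ gives $w\cdot w(z)\ge1$, so $w=w(z)$.
\end{proof}

\begin{lemma}\label{lm:growth}
As $\gamma\to\infty$ in $\Gamma$, we have $-\la X,\gamma X'\ra/\kappa(x,\gamma x')\to+\infty$, uniformly for $X,X'$ in a compact subset of $\Omega$ and $x,x'$ in a compact subset of $H_g$.
\end{lemma}

\begin{proof}
It is enough to consider sequences with $\gamma_n\to a$, $\gamma_n^{-1}\to b$, $X_n\to X$ and $X_n'\to X'$, along which the limit in (M2) exists. Then
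\begin{equation}\label{eq:limit}
-\la X_n,\gamma_nX_n'\ra/\|\rho(\gamma_n)\|\to\la X,\alpha\ra\la X',\beta\ra~,
\end{equation}
and this limit is positive.

Fix $o\in H_g$, and choose $\eta\in\Gamma$ with $\eta a\ne b$. The points $\eta\gamma_no$ and $(\eta\gamma_n)^{-1}o$ have distinct limits at infinity, so their Gromov product at $o$ is bounded. Since $H_g$ is Gromov hyperbolic, $d(o,\eta\gamma_no)\le\ell_g(\eta\gamma_n)+O(1)$. By assumption (1),
$$ d(o,\gamma_no)\le L(\eta\gamma_n)+O(1)\le\log\|\rho(\gamma_n)\|+O(1)~. $$
So the denominator is $O(\|\rho(\gamma_n)\|^{1/K})$, and $K>1$.
\end{proof}

\begin{lemma}\label{lm:inside}
If $X\in\HH$ and $-\la X,\gamma X\ra\to+\infty$ as $\gamma\to\infty$, then $X\in\Omega$ or $-X\in\Omega$.
\end{lemma}

\begin{proof}
Any two distinct points of $\partial\Gamma$ are the limits of $\gamma_n$ and $\gamma_n^{-1}$ for some sequence. The limit (\ref{eq:limit}) holds for arbitrary vectors, so $\la X,\cdot\ra$ does not take both signs on $\Lambda$. After changing the sign of $X$, we may assume that it is non-positive on $\Lambda$.

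Suppose that it vanishes on $\xi(a)$. Let $\gamma_n\to a$ along a geodesic ray of $\Gamma$. Along a subsequence, $\gamma_n^{-1}\to b$ and $\gamma_n^{-1}a\to c$ with $c\ne b$. Put $Z_n=\gamma_n^{-1}X$. Since $-\la Z_n,X\ra\to\infty$, the Euclidean norm $|Z_n|$ tends to infinity. We may assume that $Z_n/|Z_n|\to Z$.

The vector $Z$ is null, non-positive on $\Lambda$, and orthogonal to $\xi(c)$. By Lemma \ref{lm:graph} and (M1), $Z\in\xi(c)$. Now (M2) gives
$$ \frac{X}{\|\rho(\gamma_n)\|\,|Z_n|}=\frac{\rho(\gamma_n)}{\|\rho(\gamma_n)\|}\,\frac{Z_n}{|Z_n|}\longrightarrow-\la Z,\beta\ra\alpha\ne0~. $$
This is absurd, because the left-hand side tends to $0$.
\end{proof}

\subsection{Finitely many orbits}

Let $\mathcal O\subset\cZ$ be a finite union of $\Gamma$-orbits. A \emph{configuration} is an equivariant map
$$ \mathcal O\ni\zeta\mapsto(X_\zeta,x_\zeta)\in\mathbb S_\zeta\times H_g~. $$
Since the action is free, configurations form a finite product of spheres and copies of $H_g$.

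\begin{prop}\label{pr:finite}
There is a configuration with $\kappa(x_\zeta,x_{\zeta'})\le-\la X_\zeta,X_{\zeta'}\ra$ for all $\zeta,\zeta'\in\mathcal O$.
\end{prop}

\begin{proof}
Consider the function on configurations
$$ s=\inf_{\zeta,\zeta'\in\mathcal O}\ \frac{-\la X_\zeta,X_{\zeta'}\ra}{\kappa(x_\zeta,x_{\zeta'})}~. $$
Taking $\zeta=\zeta'$ shows that $s\le1$. We must find a configuration with $s=1$.

\emph{Step 1: $s$ has a positive maximum.} Choose the $X_\zeta$ as in Lemma \ref{lm:graph}(1), and the $x_\zeta$ arbitrarily. By (M1) the $X_\zeta$ lie in $\Omega$ and have pairwise negative products. So $s>0$ by Lemma \ref{lm:growth}.

The function $s$ is upper semicontinuous. If $s\ge s_0>0$, then (\ref{eq:bound}) gives
$$ \kappa(x_\zeta,\gamma x_\zeta)\le s_0^{-1}\cosh\delta(\zeta,\gamma\zeta)~, $$
which confines each $x_\zeta$ to a compact set. So the maximum is attained. We fix a maximizing configuration, and suppose that its value $s$ is less than $1$.

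\emph{Step 2: only finitely many ratios matter.} We have $-\la X_\zeta,\gamma X_\zeta\ra\ge s\,\kappa(x_\zeta,\gamma x_\zeta)\to\infty$. By Lemma \ref{lm:inside}, each $X_\zeta$ lies in $\Omega$ or in $-\Omega$. The sign is the same for all $\zeta$: otherwise Lemma \ref{lm:growth} would produce a negative ratio. After a global change of sign, all $X_\zeta$ lie in $\Omega$.

By Lemma \ref{lm:growth} again, near our configuration all ratios exceed $1$, except for those of finitely many orbits of pairs. So $s$ is locally the minimum of finitely many smooth functions.

\emph{Step 3: equilibrium.} Call a pair \emph{active} if its ratio equals $s$. Its two elements are then distinct. At a maximum, $0$ lies in the convex hull of the differentials of the active ratios, since otherwise some variation would increase all of them. So there are $\Gamma$-invariant weights $c_{\zeta\zeta'}=c_{\zeta'\zeta}\ge0$, supported on active pairs and not all zero, such that the configuration is a critical point of
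$$ \sum c_{\zeta\zeta'}\big(-\la X_\zeta,X_{\zeta'}\ra-s\,\kappa(x_\zeta,x_{\zeta'})\big)~. $$
Here the sum is over orbits of unordered pairs, and $s$ is held constant.

Choose $\zeta$ belonging to a pair of positive weight, and write $(X,x)=(X_\zeta,x_\zeta)$. Let $(Y_j,y_j)$ be the values of the configuration at the finitely many $\zeta'$ with $c_{\zeta\zeta'}>0$, and let $c_j$ be these weights. Let $e_j$ be a unit vector at $x$ pointing to $y_j$ (arbitrary if $y_j=x$). Put
$$ C_j=\kappa(x,y_j)~,\quad S_j=\sinh(d(x,y_j)/K)~,\quad C_{ij}=\kappa(y_i,y_j)~,\quad W=\sum_jc_jY_j~. $$
Varying $x$ in $H_g$, and then $X$ in $\mathbb S_\zeta$, we obtain
\begin{equation}\label{eq:equil}
\sum_jc_jS_je_j=0~,\qquad W\perp\zeta\cap X^\perp~.
\end{equation}

\emph{Step 4: the contradiction.} By (\ref{eq:equil}), the vector $U=W+\la W,X\ra X$ is orthogonal to all of $\zeta$. Since $\zeta^\perp$ is positive definite, $\la U,U\ra\ge0$.

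On the other hand $-\la X,Y_j\ra=sC_j$, and $-\la Y_i,Y_j\ra\ge sC_{ij}$ for all $i,j$, including $i=j$. Since $0<s<1$,
\begin{align*}
\la U,U\ra=\la W,W\ra+\la W,X\ra^2&\le\sum_{i,j}c_ic_j\,(s^2C_iC_j-sC_{ij})\\
&<s^2\sum_{i,j}c_ic_j\,(C_iC_j-C_{ij})~.
\end{align*}
The metric $g/K^2$ has curvature at most $-1$. Comparison with the hyperbolic law of cosines gives $C_iC_j-C_{ij}\le S_iS_j\,g(e_i,e_j)$. Therefore
$$ \la U,U\ra<s^2\,\Big|\sum_jc_jS_je_j\Big|^2=0~, $$
a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{tm:ads}}

Apply Proposition \ref{pr:finite} to all pairs $(\mathcal O,K)$ with $1<K\le2$. They form a directed set, with $\mathcal O$ increasing and $K$ decreasing. For $\zeta\in\mathcal O$, (\ref{eq:bound}) gives $d(x_\zeta,\gamma x_\zeta)\le2\delta(\zeta,\gamma\zeta)$. So $(X_\zeta,x_\zeta)$ stays in a compact set depending only on $\zeta$. By Tychonoff's theorem, a subnet converges pointwise to an equivariant map defined on all of $\cZ$, with
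$$ \cosh d(x_\zeta,x_{\zeta'})\le-\la X_\zeta,X_{\zeta'}\ra~. $$
Put $\Sigma=\{X_\zeta:\zeta\in\cZ\}$ and $f(X_\zeta)=x_\zeta$. The inequality shows that $f$ is well defined. Two distinct points of a timelike sphere satisfy $-\la X,Y\ra<1$, so $\Sigma$ meets each timelike sphere exactly once. This proves (2). \qed

\section{Maps from products of surfaces}

Fix $h_1,\dots,h_k\in\cT$. Call a pair $(a,h)\in\R_{\ge0}^k\times\cT$ \emph{admissible} if there is a map of weights $a$ from $(h_1,\dots,h_k)$ to $h$.

\subsection{Convexity of the set of admissible pairs}

\begin{lemma}\label{lm:adm}
\begin{enumerate}
\item If $(a,h)$ is admissible, then $\ell_h(\gamma)\le\sum a_i\ell_{h_i}(\gamma)$ for all $\gamma\in\Gamma$.
\item The set of admissible pairs is closed.
\item For every maximal lamination $\lambda$, this set is convex in the coordinates $(a,\sigma_\lambda(h))$.
\end{enumerate}
\end{lemma}

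\begin{proof}
(1) Compare $m(x)$ and $m(\gamma x)$, with each $x_i$ on the axis of $\gamma$.

(2) Let $(a^n,h^n)\to(a,h)$. Compose the given maps with equivariant maps $H_{h^n}\to H_h$ whose Lipschitz constants tend to $1$. The images of a base point are moved a bounded distance by the generators of $\Gamma$, so they stay in a compact set. The Arzel\`a--Ascoli theorem gives a limit, which has weights $a$.

(3) By (2) it is enough to treat midpoints. Let $m',m''$ be maps of weights $a',a''$ to $h',h''$, and let $\sigma_\lambda(h)=\frac12(\sigma_\lambda(h')+\sigma_\lambda(h''))$. By Theorem \ref{tm:shear}(3), $\ell_h\le\frac12(\ell_{h'}+\ell_{h''})$ on $\Gamma$. Theorem \ref{tm:ads} and (\ref{eq:ads}) then give a map $m$ of weights $(\frac12,\frac12)$ from $(h',h'')$ to $h$. The map $x\mapsto m(m'(x),m''(x))$ has weights $\frac12(a'+a'')$.
\end{proof}

\subsection{Proof of Theorem \ref{tm:main}}

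Lemma \ref{lm:adm}(1) shows that (2) implies (1). Assume (1), which extends to $\cML$ by continuity. Write $a_i=Ct_i$ with $\sum t_i=1$ and $C\ge1$, and let
$$ Q=\{g\in\cT:(t,g)\text{ is admissible}\}~. $$
By Lemma \ref{lm:adm}, $Q$ is compact, and it is convex in all shear coordinates. The projection to the $i$-th factor shows that the pair formed by the $i$-th basis vector and $h_i$ is admissible. So for each maximal lamination $\lambda$, the set $Q$ contains the point with coordinates $\sum t_i\sigma_\lambda(h_i)$.

Choose $g_0\in Q$ minimizing $R(\cdot,h)$, and put $R=R(g_0,h)$. We will show that $R\le C$. This is enough: composing a map of weights $t$ to $g_0$ with the $R$-Lipschitz map of Theorem \ref{tm:thurston} then gives a map of weights $a$ to $h$.

We may assume that $R>1$. Let $P=\{\mu\in\cML:\ell_h(\mu)=1\}$. This set is compact, and $R(g,h)^{-1}=\min_P\ell_g$. Let $M\subset P$ be the set where $\ell_{g_0}$ is minimal. By Theorem \ref{tm:thurston}, some maximal lamination $\lambda$ contains the supports of all elements of $M$.

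Define $g_1\in Q$ by $\sigma_\lambda(g_1)=\sum t_i\sigma_\lambda(h_i)$. Let $(g_s)$ be the affine path in the coordinates $\sigma_\lambda$ from $g_0$ to $g_1$. It is defined for $s\in[-\eta,1]$ for some $\eta>0$, and lies in $Q$ for $s\in[0,1]$. The function
$$ D=(\ell_{g_0}-\ell_{g_{-\eta}})/\eta $$
is continuous on $P$. By convexity of lengths, $\ell_{g_s}\ge\ell_{g_0}+sD$ on $P$ for $s\in[0,1]$. By Theorem \ref{tm:shear}(2), for $\mu\in M$ we have
$$ D(\mu)=\ell_{g_1}(\mu)-\ell_{g_0}(\mu)=\sum t_i\ell_{h_i}(\mu)-R^{-1}~. $$

Suppose that $D>0$ on $M$. Then $D$ is bounded below by a positive constant on a neighborhood of $M$. Outside this neighborhood, $\ell_{g_0}$ is bounded away from its minimum. So $\min_P\ell_{g_s}>\min_P\ell_{g_0}$ for small $s>0$, contrary to the choice of $g_0$.

Hence $\sum t_i\ell_{h_i}(\mu)\le R^{-1}$ for some $\mu\in M$. Assumption (1) gives
$$ 1=\ell_h(\mu)\le C\sum t_i\ell_{h_i}(\mu)\le C/R~, $$
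so $R\le C$. \qed

\subsection{The condition on the weights}

\begin{prop}\label{pr:sharp}
For every $C\in(0,1)$ there are $h,h_1,h_2\in\cT$ such that $\ell_h\le\frac C2(\ell_{h_1}+\ell_{h_2})$ on simple closed curves, while there is no map of weights $(\frac C2,\frac C2)$ from $(h_1,h_2)$ to $h$.
\end{prop}

\begin{proof}
Fix a pants decomposition $\alpha$. Choose $g$ and $h$ for which all curves of $\alpha$ have length $\varepsilon$ and $C\varepsilon/2$ respectively. Let $\gamma$ be a figure-eight curve in one pair of pants. As $\varepsilon\to0$, $\ell_g(\gamma)$ and $\ell_h(\gamma)$ have the same positive limit. Fix $\varepsilon$ so that $\ell_h(\gamma)>C\ell_g(\gamma)$.

Let $h_1,h_2$ be obtained from $g$ by twisting by $\pm t$ along $\alpha$, and put $f_t=\frac12(\ell_{h_1}+\ell_{h_2})$. Twisting does not change the length of $\gamma$, so Lemma \ref{lm:adm}(1) rules out a map for every $t$.

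For $\mu\in\cML$, $f_t(\mu)$ is even and convex in $t$, hence non-decreasing for $t\ge0$. It tends to infinity if $\mu$ crosses $\alpha$. Otherwise $\mu$ is supported in $\alpha$, and $\ell_h(\mu)=\frac C2f_t(\mu)$. So the open sets $\{\ell_h<Cf_t\}$ increase with $t$ and cover the compact space of projective measured laminations. One of them is the whole space.
\end{proof}

\section{Energies and landslides}

\subsection{Merging maps}

\begin{lemma}\label{lm:merge}
If there is a map $m$ of weights $(a_i)$ from $(h_1,\dots,h_k)$ to $h$, then $\cE(h)\le\sum a_i\cE(h_i)$ for every energy $\cE$.
\end{lemma}

\begin{proof}
Let $u_i:N\to(S,h_i)$ be Lipschitz maps in the given class. Lift them to maps $\tilde u_i$, equivariant for the same homomorphism $\pi_1N\to\Gamma$. Then $m(\tilde u_1,\dots,\tilde u_k)$ descends to a Lipschitz map $u:N\to(S,h)$ in the same class.

Suppose first that $m$ is differentiable at $(\tilde u_1(x),\dots,\tilde u_k(x))$ for almost every $x$. Then almost everywhere $du=\sum A_i\,du_i$, where $A_i$ has operator norm at most $a_i$. A linear contraction of $\R^2$ is a convex combination of isometries, so $\|du\|\le\sum a_i\|du_i\|$. Minkowski's inequality gives the desired bound.

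In general, take vector fields spanning every tangent plane of $S$. Composing their flows gives a finite-dimensional family of diffeomorphisms $\phi_v$, with $\phi_0$ the identity, such that $v\mapsto\phi_v(y)$ is a submersion for small $v$ and all $y\in S$. By the theorems of Rademacher and Fubini, the maps $\phi_{v_i}\circ u_i$ satisfy the assumption above for almost all small $(v_1,\dots,v_k)$. The Lipschitz constant of $\phi_v$ tends to $1$ as $v\to0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:energy}]
Part (1) follows from Theorem \ref{tm:main} and Lemma \ref{lm:merge}.

For (2), let $P=\{\mu\in\cML:\ell_h(\mu)=1\}$, and view each $\ell_g$ as an element of the Banach space $C^0(P)$. For $f\in C^0(P)$ define
$$ \Psi(f)=\inf\Big\{\sum a_i\cE(h_i)\ :\ a_i\ge0,\ \sum a_i\ge1,\ f\le\sum a_i\ell_{h_i}\Big\}~, $$
where all finite families $(a_i,h_i)$ are allowed. The function $\Psi$ is non-negative, non-decreasing and convex. It is bounded on bounded sets, hence continuous. By part (1), $\Psi(\ell_g)=\cE(g)$ for all $g\in\cT$.

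By the Hahn--Banach theorem, $\Psi$ has a subgradient $\nu$ at $\ell_h$. Since $\Psi$ is non-decreasing, $\nu$ is a positive measure on $P$. Put $c=\cE(h)-\int\ell_h\,d\nu$. Then $\Psi(f)\ge c+\int f\,d\nu$ for all $f$, with equality at $\ell_h$. Taking $f=\ell_g$ gives the inequality of the statement. Taking $f=2\ell_h$ gives $2\cE(h)\ge\Psi(2\ell_h)\ge2\cE(h)-c$, so $c\ge0$.
\end{proof}

\subsection{The function $F$}

\begin{proof}[Proof of Corollary \ref{cr:F}]
Let $\|\cdot\|_1$ be the sum of the singular values. The fact that minimal Lagrangian maps minimize $\int\|du\|_1$ is known, see \cite{BMS3}; here is the argument.

Normalize so that $h=h^\star(b\,\cdot,b\,\cdot)$. Then $\|d(\mathrm{id})\|_1=\tr b$. Since $b$ satisfies the Codazzi equation, the Levi-Civita connections are related by $\nabla^h=b^{-1}\nabla^{h^\star}b$. Let $u$ be Lipschitz and homotopic to the identity. Let $u_t$ be the $h$-geodesic homotopy from the identity to $u$, with initial velocity $v$. Convexity of $d_h$ shows, as in Lemma \ref{lm:merge}, that almost everywhere
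$$ \|du_t\|_1\le(1-t)\tr b+t\|du\|_1~. $$
The derivative of the left-hand side at $t=0$ is $\tr(b\nabla^hv)=\operatorname{div}_{h^\star}(bv)$, whose integral vanishes. Hence $\int\|du\|_1\,da_{h^\star}\ge F(h^\star,h)$. So $F(h^\star,\cdot)$ is the energy with $N=(S,h^\star)$, $p=1$ and the norm $\|\cdot\|_1$.

Convexity now follows from Corollary \ref{cr:path} and Lemma \ref{lm:merge}. The function $F(h^\star,\cdot)$ is proper and real-analytic \cite{BMS2}. A non-constant earthquake path is a proper real-analytic map $\R\to\cT$ \cite{Ker1,Ker2}. If $F(h^\star,\cdot)$ were affine on an interval of such a path, it would be affine on all of $\R$. This is impossible, because it tends to $+\infty$ at both ends.
\end{proof}

\subsection{Landslide orbits}

Let $h_\theta$ be the first component of the image of a pair $(h,h^\star)$ under the landslide of parameter $e^{i\theta}$.

\begin{prop}\label{pr:landslide}
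For $\tau\in(0,\pi)$ there is a map from $(h_{\theta+\tau},h_{\theta-\tau})$ to $h_\theta$ with both weights equal to $1/(2\cos(\tau/2))$. Hence every energy satisfies
$$ 2\cos(\tau/2)\,\cE(h_\theta)\le\cE(h_{\theta+\tau})+\cE(h_{\theta-\tau})~. $$
\end{prop}

\begin{proof}
By \cite[Lemma 1.9]{BMS1} and the flow property, the anti-de Sitter manifold with left and right metrics $h_{\theta\pm\tau}$ contains a smooth spacelike Cauchy surface with induced metric $\cos^2(\tau/2)h_\theta$. Its lift $\Sigma\subset\HH$ is an entire spacelike graph, so it meets each circle $\mathbb S_\zeta$ exactly once, transversally. Let $m(\zeta)$ be the intersection point.

Join $\zeta$ to $\zeta'$ by the path $e^{tA}\zeta$, $t\in[0,1]$, where $A$ generates the boosts of Section \ref{ssc:pseudo}. Write $m(e^{tA}\zeta)=e^{tA}Y(t)$ with $Y(t)\in\mathbb S_\zeta$. The velocity of this curve is $e^{tA}(AY+\dot Y)$, with $AY\in\zeta^\perp$ and $\dot Y\in\zeta$. Its square is at most $\la AY,AY\ra\le\delta(\zeta,\zeta')^2$. So $m$ is $1$-Lipschitz from $(\cZ,\delta)$ to the induced metric of $\Sigma$. We conclude by (\ref{eq:ads}) and Lemma \ref{lm:merge}.
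\end{proof}

\end{document}
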